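\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[body={16cm,22cm},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}

\title{Regularity of Sub-Riemannian Minimizers: The critical step}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study length minimizers of smooth sub-Riemannian structures of arbitrary rank. We prove that they are of class $C^1$ if the step is at most six, and that their velocity is H\"older continuous if the step is at most five. The number six is optimal. With no restriction on the step we obtain H\"older continuity of the velocity in corank one, in particular in dimension three, and for abelian connections. We also prove that every minimizer of every smooth structure is smooth on an open dense set of times, which was known in the analytic case.
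\end{abstract}

\section*{Introduction}

In this paper we study the regularity of shortest paths. In step six we apply a Goh transformation, which Agrachev and Beschastnyi used in~\cite{AB} to compute Jacobi curves. We consider the problem
\begin{equation}
\label{eq:problem}
\dot q=\sum_{i=1}^r u_if_i(q),\qquad u\in\R^r,\qquad q\in M,
\end{equation}
$$
q(0)=q_0,\qquad q(T)=q_T,\qquad \int_0^T|u(t)|_{q(t)}\,dt\to\min .
$$
Here $M$ is a smooth $n$-dimensional manifold, the vector fields $f_i$ are smooth and bracket generating, and $|\cdot|_q$ is a Euclidean norm on $\R^r$ that depends smoothly on $q$. We do not assume analyticity, equiregularity or constant rank. The \textit{step} at $q$ is the least $s$ such that the brackets of length at most $s$ span $T_qM$. A \textit{minimizer} is an optimal trajectory $\gamma$ whose control satisfies $|u(t)|_{\gamma(t)}=1$.

The regularity of minimizers is a well known problem, see~\cite[Problem 10.1]{montgomery} and~\cite{agr_open}. They are smooth in step two~\cite{ABB} and in Carnot groups of step three~\cite{TY,LLMV}. They are $C^1$ for structures of rank two and step at most four~\cite{BCJPS}, for analytic structures in dimension three~\cite{BFPR}, and for analytic equiregular metabelian structures of rank two~\cite{LPS} (see also~\cite{monti}). In general they have no corners~\cite{HL1}, they have tangent lines~\cite{MPV,HL2}, and their velocity is H\"older continuous in an integral sense~\cite{LZ}. They are smooth under a strong Legendre condition~\cite{boarotto}, and for analytic structures they are analytic on an open dense set of times~\cite{sussmann}. On the other hand they need not be smooth~\cite{CJM,RSS}, and in step five they need not be $C^2$~\cite{CLN}. To our knowledge, $C^1$ regularity was open already in step three, and also for smooth structures in dimension three.

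We find the exact range of steps in which all minimizers are $C^1$: this is true up to step six and false from step seven on. We also prove it for every step in corank one, and we remove the analyticity assumption from the open dense regularity theorem of Sussmann.

In~\cite{AB} the variations are pulled back by the flow of the reference control and arranged in a flag of Goh subspaces, which defines the order of the extremal. The identities that hold below this order are differentiated, and the second variation is integrated by parts until it becomes continuous in a much weaker norm. We use an analogous flag for the end-point map and, in order six, a similar integration by parts, and combine them with the cut and correction method of Leonardi--Monti~\cite{LM} and Hakavuori--Le Donne~\cite{HL1,HL2}. In~\cite{HL2} that method lowers the step by one after a blow-up. Here it leads directly to step two, with an error that is summable over the scales.

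Section~\ref{sec:nilp} collects standard facts and fixes the notation. In Section~\ref{sec:goh} we define the order of a minimizer and state the results. The model problem of step two is treated in Section~\ref{sec:model}. Section~\ref{sec:heur} explains informally where the number six comes from, and the proofs follow in Sections~\ref{sec:cut} and~\ref{sec:six}. In Section~\ref{sec:dense} we prove smoothness on an open dense set. In Section~\ref{sec:example} we show that the bounds on the step and on the corank are optimal.

\section{Free nilpotent algebras and short controls}
\label{sec:nilp}

Let $\fn=\fn_1\oplus\dots\oplus\fn_N$ be the free nilpotent Lie algebra of step $N$ generated by $\fn_1=\R^r$, with an $\mathrm{O}(r)$-invariant Euclidean norm. For a subspace $V\subset\R^r$ we denote by $\fn_k(V)$ the span of the brackets of $k$ vectors of $V$.

Given a bounded control $v$ on a compact interval, we solve $\dot g=gv$ in the group $\exp\fn$ starting from the identity, and denote by $Z(v)=Z_1(v)+\dots+Z_N(v)$ the logarithm of the final point. The concatenation $v*v'$ corresponds to the product in the group, and the control $\check v$ that runs the same path backwards corresponds to the inverse. The component $Z_k(v)$ is a linear function of the iterated integral
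\begin{equation}
\label{eq:iterated}
\int_{t_1<\dots<t_k}v(t_1)\otimes\dots\otimes v(t_k)\,dt_1\dots dt_k .
\end{equation}
So $|Z_k(v)|\le C\|v\|_{L^1}^k$, and $Z_k(v)\in\fn_k(V)$ if $v$ takes values in $V$. If $Pv$ is the primitive of $v$ vanishing at the initial time, then $Z_1(v)=\int v$ and $Z_2(v)=\frac12\int[Pv,v]$. We call $Z_2(v)$ the \textit{area} of $v$.

By the Chow theorem and homogeneity, for $Y\in\fn$ and $m\le N$ there is a control $v$ with
\begin{equation}
\label{eq:chow}
Z_k(v)=Y_k\quad(k\le m),\qquad \|v\|_{L^1}\le C\sum_{k\le m}|Y_k|^{1/k}.
\end{equation}
In particular for $Y\in\fn_k$ there is $v$ with $Z(v)=Y$ and $\|v\|_{L^1}\le C|Y|^{1/k}$. We call it a \textit{$Y$-arc}. By rescaling a fixed $Y$-arc and a fixed $(-Y)$-arc we get $cY$-arcs that depend continuously on $c\in\R$.

Let $X_1,\dots,X_r$ be smooth vector fields near a closed ball $\Omega\subset\R^n$. For $Y\in\fn$ let $X_Y$ be the corresponding combination of their brackets. The Chen--Strichartz formula~\cite{strichartz} says that for small $\|v\|_{L^1}$ the flow of $\sum v_i(t)X_i$ at the final time is
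\begin{equation}
\label{eq:CS}
\exp(X_{Z(v)})+O(\|v\|_{L^1}^{N+1}).
\end{equation}
We also need the Campbell--Hausdorff formula: if the fields $U_i$ are $O(\eps)$ together with their derivatives, then
\begin{equation}
\label{eq:BCH}
\exp(U_p)\circ\dots\circ\exp(U_1)=\exp\Big(\sum_iU_i+\frac12\sum_{i<j}[U_i,U_j]\Big)+O(\eps^3).
\end{equation}
Both remainders are estimated in $C^1(\Omega)$, with constants that depend on bounds for finitely many derivatives of the fields. Finally, $\exp(U)(q)=q+U(q)+O(\|U\|_{C^1}|U(q)|)$.

The next lemma is the simplest instance of a Goh transformation.

\begin{lemma}
\label{lem:weak}
If $v,v'$ lie in a bounded subset of $L^1([0,1],\R^r)$, then
$$
|Z(v)-Z(v')|\le C\sup|Pv-Pv'|.
$$
\end{lemma}
\begin{proof}
The difference of the integrals \eqref{eq:iterated} is a sum of $k$ iterated integrals, each having one factor $v-v'$. We integrate first in the variable of that factor.
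\end{proof}

\section{Goh subspaces and the order of a minimizer}
\label{sec:goh}

We fix a minimizer $\gamma:[0,T]\to M$ with control $u$. Let $\Phi_t$ be the flow of \eqref{eq:problem} under this control. On a small coordinate ball $\Omega$ centered at $q_0$ we consider the fields $X^t_Y=(\Phi_t^{-1})_*f_Y$. They are bounded and Lipschitz in $t$ in every $C^k$ norm, and
\begin{equation}
\label{eq:deriv}
\frac{d}{dt}X^t_Y=X^t_{[u(t),Y]},\qquad Y\in\fn_k,\quad k<N.
\end{equation}
Taking $N$ large, we define the \textit{Goh subspaces}
\begin{equation}
\label{eq:flag}
\Gamma^j=\spn\{X^t_Y(q_0)\,:\,t\in[0,T],\ Y\in\fn_k,\ k\le j\},\qquad \Gamma^0=\{0\}.
\end{equation}
The \textit{order} of $\gamma$ is the least $j$ with $\Gamma^j=T_{q_0}M$. These are analogues, for the end-point map, of the notions of~\cite[Section 4]{AB}. The order does not exceed the step at any point of $\gamma$. It is greater than $j$ exactly when a non-zero solution of the adjoint equation annihilates all brackets of length at most $j$ along the whole curve.

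We are going to prove the following results.

\begin{theorem}
\label{thm:main}
A minimizer of order at most six is of class $C^1$. A minimizer of order at most five is of class $C^{1,1/20}$. In particular this holds for all minimizers of a structure of step at most six, respectively five.
\end{theorem}

\begin{corollary}
\label{cor:seven}
For $r=2$, and for Carnot groups of any rank, all minimizers are $C^1$ if the step is at most seven, and $C^{1,1/20}$ if the step is at most six.
\end{corollary}

\begin{theorem}
\label{thm:fibered}
Let the step be at most $s$ and let $r<n$. Assume that near every point there are coordinates $(x,z)\in\R^r\times\R^{n-r}$ and a frame of the distribution of the form
$$
f_i=\partial_{x_i}+\sum_{j=1}^{n-r}a_{ij}(x,z)\partial_{z_j},
$$
such that either \textup{(A)} $n-r=1$, or \textup{(B)} the functions $a_{ij}$ do not depend on $z$. Then every minimizer is of class $C^{1,1/(4s)}$.
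\end{theorem}

\begin{theorem}
\label{thm:dense}
Every minimizer is $C^\infty$ on an open dense subset of $[0,T]$.
\end{theorem}

Let us comment on these statements.
\begin{enumerate}
\item Case (A) contains all smooth structures of corank one, in particular all structures of rank two in dimension three. Case (B) contains the bracket generating connections on principal bundles with abelian group, and so all metabelian Carnot groups. The metric is arbitrary in both cases.
\item In Section~\ref{sec:example} we give a minimizer which is not $C^1$, in step seven and corank two.
\item We do not claim that the H\"older exponents are optimal. By~\cite{CLN} the exponent in step five cannot exceed $1/2$.
\end{enumerate}

Theorems~\ref{thm:main} and~\ref{thm:fibered} will be proved together. For the first we put $H=T_{q_0}M$ and $m=5$ or $m=6$. The second is local, so there we assume that $\gamma$ lies in one chart. In cases (A) and (B) we use only $k\ge2$ in \eqref{eq:flag}, we let $H$ be the $z$-space, and we let $m$ be the least index with $\Gamma^m=H$, so that $2\le m\le s$. In all cases
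$$
\Gamma^m=H,\qquad\text{and we take}\quad N=m(m+1).
$$
Until the end of Section~\ref{sec:six} constants depend only on the structure and on $\gamma$.

For an interval $J\subset[0,T]$ we denote by $u_J$ the mean value of $u$ on $J$. Let $0<\kappa\le1$. We say that a subspace $V\subset\R^r$ is \textit{$\kappa$-spanned} by intervals $J_1,\dots,J_p$, $p\le r$, if $V=\spn\{u_{J_i}\}$ and each $y\in V$ can be written as $\sum a_iu_{J_i}$ with $|a_i|\le|y|/\kappa$. The next lemma plays the role of~\cite[Lemma 4.1]{AB}.

\begin{lemma}
\label{lem:gain}
Let $W\subset[0,T]$ be an interval, $a\in W$, and let $V$ be $\kappa$-spanned by subintervals of $W$. Let $3\le j\le m$ and let $\lambda$ be a unit covector that annihilates $\Gamma^{j-1}$. Assume that $Y$ is a bracket of $k$ vectors, $1\le k<j$, each of which is a unit vector of $V$ or a mean $u_J$ with $J\subset W$. Then
$$
|\langle\lambda,X^a_{[Y,Y']}(q_0)\rangle|\le C\frac{|W|}{\kappa}|Y'|,\qquad \forall Y'\in\fn_{j-k}.
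$$
In particular $|\langle\lambda,X^a_Z(q_0)\rangle|\le C\kappa^{-1}|W||Z|$ for all $Z\in\fn_j(V)$.
\end{lemma}
\begin{proof}
Let $k=1$. The function $\langle\lambda,X^t_{Y'}(q_0)\rangle$ vanishes identically. By \eqref{eq:deriv} we have $\langle\lambda,X^t_{[u(t),Y']}(q_0)\rangle=0$ for a.e.\ $t$, and therefore
$$
|\langle\lambda,X^a_{[u(t),Y']}(q_0)\rangle|\le C|W||Y'|\qquad\text{for a.e. }t\in W.
$$
It remains to take means and linear combinations. If $Y$ is a bracket of $y_1,\dots,y_k$, then $\mathrm{ad}\,Y$ is a signed sum of products of the $\mathrm{ad}\,y_i$. So $[Y,Y']$ is a sum of terms $[y_i,Y'']$ with $|Y''|\le C|Y'|$, and we are back to $k=1$. For the last claim we expand $Z$ in brackets of an orthonormal basis of $V$.
\end{proof}

To produce such subspaces we use chords. For $J=[a,a+h]$ put
$$
\bar u(\tau)=u(a+h\tau),\quad\tau\in[0,1],\qquad S_\kappa(J)=\{P\bar u(\tau)\,:\,\kappa\le\tau\le1\}.
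$$
Every element of $S_\kappa(J)$ has the form $\tau u_{J'}$ with $\tau\le1$, $J'\subset J$ and $|J'|\ge\kappa|J|$. For a compact set $S\subset\R^r$ let
$$
D(S)=\max\{\kappa^{-p}|x_1\wedge\dots\wedge x_p|\,:\,0\le p\le r,\ x_i\in S\},
$$
where the empty product has norm one. Let $V(S)$ be the span of a maximizing tuple. This is close to the minimal height used in~\cite{HL2}.

\begin{lemma}
\label{lem:chords}
The coordinates of $y\in V(S)$ with respect to the maximizing tuple are at most $|y|/\kappa$ in absolute value. If $S'\supset S$ is compact, then $\dist(x,V(S))\le\kappa D(S')/D(S)$ for all $x\in S'$.
\end{lemma}
\begin{proof}
Removing $x_i$ from the tuple does not increase the maximized quantity. So the distance from $x_i$ to the span of the other vectors is at least $\kappa$, which gives the first claim. Adding $x$ to the tuple gives the second.
\end{proof}

\section{The model problem of step two}
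\label{sec:model}

For $J=[a,a+h]$ we define the \textit{excess} (compare~\cite{MPV}) and the \textit{defect} by
$$
\theta(J)=\Big(\frac1h\int_J|u-u_J|^2dt\Big)^{1/2},\qquad
\delta(J)=\|\bar u\|^2-\inf_w\|w\|^2 .
$$
Here $\|\cdot\|$ is the $L^2$ norm on $[0,1]$ computed with $|\cdot|_{\gamma(a)}$, and $w$ runs over the controls on $[0,1]$ with the same mean and area as $\bar u$. So $\delta(J)$ measures how far $\bar u$ is from being optimal in the free group of step two. In this section we show that the defect controls the regularity.

Up to a factor, the entries of the area of $w$ are $A(w_i,w_j)$, where
$$
A(\phi,\chi)=\int_0^1(\chi\,P\phi-\phi\,P\chi)\,d\tau .
$$

\begin{lemma}
\label{lem:area}
The area of a control $w$ on $[0,1]$ can be changed by any $Y\in\fn_2$, keeping the mean and increasing $\|w\|^2$ by at most $C|Y|$. The constant does not depend on $w$.
\end{lemma}
\begin{proof}
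We use an orthonormal basis and change one entry $(i,j)$ at a time. There is a function $F=\sum_{k=1}^{2r+1}c_ke^{2\pi\mathrm{i}k\tau}$ with $\sum|c_k|^2=1$ that satisfies the $2r$ complex linear conditions $\int Fw_l=A(F,w_l)=0$, $l=1,\dots,r$. Its real and imaginary parts $\phi,\chi$ satisfy the same conditions, they have zero mean, and
$$
A(\phi,\chi)=\sum_k\frac{|c_k|^2}{2\pi k}\ge\frac1{2\pi(2r+1)}.
$$
We add $\mu\phi$ to $w_i$ and $\pm\mu\chi$ to $w_j$. This changes $A(w_i,w_j)$ by $\pm\mu^2A(\phi,\chi)$, keeps the other independent entries, and increases $\|w\|^2$ by $\mu^2$.
\end{proof}

\begin{proposition}
\label{prop:decay}
There are $\rho\in(0,1)$ and $C$ such that for all intervals $J'\subset J$ with $|J'|=\rho|J|$
$$
\theta(J')\le\frac{\sqrt\rho}{2}\,\theta(J)+C\sqrt{\delta(J)}.
$$
\end{proposition}
\begin{proof}
We expand $\bar u=\sum_{k\ge0}c_kp_k$, $c_k\in\R^r$, in the orthonormal Legendre polynomials of $[0,1]$, as is usual for the L\'evy area~\cite{FH}. Let $b_k=((2k+1)(2k+3))^{-1/2}$. The classical identities $2Pp_0=p_0+b_0p_1$ and $2Pp_k=b_kp_{k+1}-b_{k-1}p_{k-1}$, $k\ge1$, give
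$$
A(p_k,p_{k+1})=b_k,\qquad A(p_k,p_l)=0\quad\text{if }|k-l|\ne1.
$$
Put $E_l=\sum_{k\ge l}|c_k|^2_{\gamma(a)}$. For $l\ge1$ the polynomial $\sum_{k<l}c_kp_k$ has the same mean as $\bar u$, and its area differs from that of $\bar u$ by at most $CE_{l-1}/l$. By Lemma~\ref{lem:area}
$$
E_l\le\delta(J)+\frac Cl E_{l-1}.
$$
Since $C/l\le1/4$ for large $l$, it follows that $E_l\le C4^{-l}E_1+2\delta(J)$ for all $l\ge1$.

Fix $\eps>\delta(J)$ and let $l\ge1$ be the first index with $4^{-l}E_1\le\eps$. Then $E_l\le C\eps$, and $|c_k|^2\le C4^{-k}E_1$ for $1\le k<l$. The numbers $\sup|p_k'|$ grow polynomially. Hence $\sum_{k<l}c_kp_k$ has Lipschitz constant at most $C\sqrt{E_1}\le C\theta(J)$, and its $L^2$ distance from $\bar u$ is at most $C\sqrt\eps$. This gives
$$
\theta(J')\le C\rho\,\theta(J)+C\rho^{-1/2}\sqrt\eps
$$
with $C$ independent of $\rho$. We let $\eps\to\delta(J)$ and fix $\rho$ small.
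\end{proof}

By a \textit{nest} we mean a sequence of intervals $I_0\supset I_1\supset\dots$ in $[0,T]$ with $|I_k|=\rho^k|I_0|$. The following is the usual Campanato iteration.

\begin{corollary}
\label{cor:campanato}
Up to a change on a null set, the following holds.
\begin{enumerate}
\item If $\delta(J)\le C|J|^{2\alpha}$ for all short $J$, where $0<\alpha\le1/2$, then $u$ is $\alpha$-H\"older continuous.
\item If $\sum_k\sqrt{\delta(I_k)}\to0$ as $|I_0|\to0$, uniformly over all nests, then $u$ is continuous.
\end{enumerate}
\end{corollary}
\begin{proof}
The bounded function $\Theta(h)=\sup_{|J|\le h}\theta(J)$ satisfies, for $h\le T$,
$$
\Theta(\rho h)\le\frac{\sqrt\rho}2\Theta(h)+C\sup_{|J|\le h}\sqrt{\delta(J)}.
$$
So $\Theta(h)=O(h^\alpha)$ in the first case and $\Theta(h)=o(1)$ in the second. For a Lebesgue point $t\in I_0$ choose a nest that shrinks to $t$. Then, again by Proposition~\ref{prop:decay},
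$$
|u(t)-u_{I_0}|\le\rho^{-1/2}\sum_k\theta(I_k)\le C\theta(I_0)+C\sum_k\sqrt{\delta(I_k)}.
$$
Thus the essential oscillation of $u$ on $I_0$ is uniformly $O(|I_0|^\alpha)$, respectively $o(1)$.
\end{proof}

\section{A heuristic argument}
\label{sec:heur}

Nothing in this section is used in the proofs. Suppose that $\delta(J)$ is not small on an interval of length $h$. Then we can shorten $\gamma$ by a multiple of $h$ while keeping the mean and the area, and the end-point moves by $O(h^3)$. An error of size $\eps^j$ in $\Gamma^j$ can be removed by arcs of length $\eps$, inserted at fixed times far from $J$. By Lemma~\ref{lem:gain} the part of the error in $\Gamma^j/\Gamma^{j-1}$ is much smaller than $h^j$, so to first order the correction costs much less than $h$.

But a displacement of size $h^3$ that persists for a long time creates a quadratic error of size $h^6$, which costs $h^{6/m}$. This is harmless for $m\le5$ and too much for $m\ge7$. For $m=6$ we must gain a small factor. We do this by cancelling the main term of the error close to $J$, using longer pieces of $\gamma$ that span the same directions. Since $\R^r$ is finite-dimensional, such pieces can be missing only at a few scales.

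\section{Cutting and correcting}
\label{sec:cut}

If we insert short controls $\omega_1,\dots,\omega_p$ into $u$ at times $\tau_1\le\dots\le\tau_p$, the end-point becomes
$$
\Phi_T\circ Q_p\circ\dots\circ Q_1(q_0),
$$
where $Q_k$ is the flow of $\omega_k$ for the fields $X_i^{\tau_k}$. Replacing $u|_J$ by $\omega$ on $J=[a,a+h]$ has the same effect on the end-point as inserting $\omega*\check u|_J$ at time $a$, provided that nothing is inserted in the interior of $J$.

\subsection{The cut}

\begin{lemma}
\label{lem:cut}
Let $J=[a,a+h]$, and let $V$ be a subspace with $\dist(x,V)\le2\kappa$ for all $x\in S_\kappa(J)$. Then there is a control $\omega$ such that
\begin{equation}
\label{eq:cut}
\int|\omega|_{\gamma(a)}\le h\Big(1-\frac{\delta(J)}4+Ch+C\kappa^{1/m}\Big),
\end{equation}
and such that $Z=Z(\omega*\check u|_J)$ satisfies
$$
Z_1=Z_2=0,\qquad Z_k\in\fn_k(V)\quad(k\le m),\qquad|Z_k|\le Ch^k\quad(k\le N).
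$$
\end{lemma}
\begin{proof}
We work with $\bar u$ and multiply the resulting control by $h$ at the end. Choose $w$ with the same mean and area as $\bar u$ and with $\|w\|^2\le\|\bar u\|^2-\delta(J)/2$. Since $\|\bar u\|^2\le1+Ch$, we get $\|w\|\le(1+\|w\|^2)/2\le1+Ch-\delta(J)/4$.

Let $\pi$ be the projection onto $V$ that is orthogonal for $|\cdot|_{\gamma(a)}$. We have $|P\bar u(\tau)|\le C\kappa$ for $\tau\le\kappa$. Together with the assumption this gives $\sup|P\bar u-P\pi\bar u|\le C\kappa$. By Lemma~\ref{lem:weak}
$$
Y=\log\big(\exp(-Z(\pi\bar u))\exp Z(\bar u)\big)=O(\kappa).
$$
By \eqref{eq:chow} there is $v$ with $\|v\|_{L^1}\le C\kappa^{1/m}$ and $Z_k(v)=Y_k$ for $k\le m$. We take $\omega=\pi w*v$. Modulo the layers of degree greater than $m$,
$$
\exp Z(\omega)\exp(-Z(\bar u))=\exp Z(\pi w)\exp(-Z(\pi\bar u)).
$$
The logarithm of the right-hand side lies in the subalgebra generated by $V$. Its first two components vanish, because $\pi w$ and $\pi\bar u$ have the same mean and area.
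\end{proof}

\subsection{The correction}

For $e\in H$ we put
$$
\|e\|_\Gamma=\sum_{j=1}^m\dist(e,\Gamma^{j-1})^{1/j}\ \ge|e|.
$$

\begin{lemma}
\label{lem:correct}
There is $\eps_0>0$ with the following property. Let $W$ be an interval with $|W|\le\eps_0$, and replace $u|_W$ by a control of $L^1$ norm at most $\eps_0$. In cases \textup{(A)}, \textup{(B)} assume that it has the same integral as $u|_W$. Write the flow of the modified control as $\Phi_T\circ\Psi$, let $\ell$ be the length of its trajectory from $q_0$, and put
$$
e=\Psi(q_0)-q_0,\qquad\sigma=\|\Psi-\id\|_{C^1(\Omega)}.
$$
Then
\begin{equation}
\label{eq:correct}
T\le\ell+C\|e\|_\Gamma+C(\sigma|e|)^{1/m}.
\end{equation}
In cases \textup{(A)}, \textup{(B)} the last term can be omitted.
\end{lemma}
\begin{proof}
Note that $|e|\le\sigma\le C\eps_0$. We fix once and for all a basis $\xi_k=X^{\tau_k}_{Y_k}(q_0)$ of $H$, with $Y_k\in\fn_{j_k}$, such that the vectors with $j_k\le j$ span $\Gamma^j$. If $\tau_k\in W$, we move $\tau_k$ to the left end of $W$. For small $\eps_0$ we get again a basis of this kind, and the dual basis $\lambda_k$ is uniformly bounded. The covector $\lambda_k$ annihilates $\Gamma^{j_k-1}$.

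We insert a $c_kY_k$-arc at time $\tau_k$. By \eqref{eq:CS} and the choice of $N$ it acts as $\exp(c_kX^{\tau_k}_{Y_k})+O(|c|^{m+1})$. So the end-point is the image under $\Phi_T$ of
$$
q_0+e+\sum_kc_k\xi_k+R(c),\qquad|R(c)|\le C|c|(\sigma+|c|),
$$
where $R$ is continuous. In cases (A), (B) all these maps preserve $x$, so $e$ and $R(c)$ lie in $H$. In case (B) the maps $\Psi$ and $\exp(c_kX^{\tau_k}_{Y_k})$ act on the fiber through $q_0$ as translations, and hence $|R(c)|\le C|c|^{m+1}$.

For a suitable $C_1$ and small $\eps_0$, the map $c\mapsto(-\langle\lambda_k,e+R(c)\rangle)_k$ sends the ball $|c|\le C_1|e|$ into itself. By the Brouwer theorem it has a fixed point. The corresponding trajectory ends at $\gamma(T)$, and
$$
|c_k|\le C\dist(e,\Gamma^{j_k-1})+C|R(c)|.
$$
So the inserted arcs have total length at most $C\|e\|_\Gamma+C|R(c)|^{1/m}$. They displace the rest of the trajectory by $O(|e|)$, which changes its length by $O(|e|)$. Since $|R(c)|\le C\sigma|e|$, the minimality of $\gamma$ gives \eqref{eq:correct}.

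In case (A) we have $\Gamma^{m-1}=\{0\}$, so $|e|^{1/m}\le\|e\|_\Gamma$. In case (B) we have $|R(c)|^{1/m}\le C|e|$.
\end{proof}

\subsection{H\"older regularity}

The next proposition and Corollary~\ref{cor:campanato} prove Theorem~\ref{thm:fibered} and the H\"older part of Theorem~\ref{thm:main}.

\begin{proposition}
\label{prop:holder}
If $m=5$, and in cases \textup{(A)}, \textup{(B)}, we have $\delta(J)\le C|J|^{1/(2m)}$ for all short intervals $J$.
\end{proposition}
\begin{proof}
Let $J=[a,a+h]$, $\kappa=h^{1/2}$ and $V=V(S_\kappa(J))$. By Lemma~\ref{lem:chords} the space $V$ is $\kappa$-spanned by subintervals of $J$, and Lemma~\ref{lem:cut} applies. We replace $u|_J$ by $\omega$ and put $e_0=X^a_Z(q_0)$. We claim that
\begin{equation}
\label{eq:e0}
\dist(e_0,\Gamma^{j-1})\le Ch^{j+1/2},\qquad j=1,\dots,m.
\end{equation}
For $j\le2$ this follows from $|Z|\le Ch^3$. For $j\ge3$ the components $Z_k$ with $k<j$ give vectors of $\Gamma^{j-1}$, and those with $k>j$ are $O(h^{j+1})$. By Lemma~\ref{lem:gain} with $W=J$, the component $Z_j$ contributes at most $Ch^{j+1}/\kappa$.

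By \eqref{eq:CS} we have $\sigma\le Ch^3$ and $e=e_0+O(h^3|e_0|)+O(h^{N+1})$. The first remainder is absent in case (B). It is $O(h^{m+1})$ if $m=5$, and also in case (A), where \eqref{eq:e0} gives $|e_0|\le Ch^{m+1/2}$. Hence \eqref{eq:e0} holds for $e$ as well, and $\|e\|_\Gamma\le Ch^{1+1/(2m)}$. If $m=5$, then also $(\sigma|e|)^{1/m}\le Ch^{6/5}$.

The new piece stays within $O(h)$ of $\gamma(a)$, and the rest of the curve is displaced by $O(h^3)$. So \eqref{eq:cut} gives
$$
\ell\le T-h\delta(J)/4+Ch^{1+1/(2m)},
$$
and the claim follows from Lemma~\ref{lem:correct}.
\end{proof}

\section{Minimizers of order six}
\label{sec:six}

In this section $m=6$ and $H=T_{q_0}M$.

\subsection{Cancelling the cubic term}

\begin{proposition}
\label{prop:six}
There is $C_0$ such that the following holds for all small $\kappa>0$. Let $J=[a,a+h]\subset W$ with $|W|\le\kappa^4$. Let $V$ be $\kappa$-spanned by intervals $J_i\subset W$ with $|J_i|\ge h/\kappa^4$, and assume that $\dist(x,V)\le2\kappa$ for all $x\in S_\kappa(J)$. Then
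$$
\delta(J)\le C_0\kappa^{1/6}.
$$
\end{proposition}
\begin{proof}
Put $\mu=\kappa^3h^2$ and $\eta=h^3/\kappa$. We will use $h\le\kappa^4$ repeatedly. Estimates of vector fields hold together with their derivatives.

1) We first construct the variation. Take $\omega$ and $Z$ from Lemma~\ref{lem:cut}. Since $Z_3\in\fn_3(V)$, we can write $Z_3=\sum_i[u_{J_i},Y_i]$ with $Y_i\in\fn_2(V)$ and $|Y_i|\le C\eta$. The step function $y=\sum_i|J_i|^{-1}\chi_{J_i}Y_i$ satisfies
$$
\int_W[u,y]\,dt=Z_3,\qquad\|y\|_{L^\infty}\le C\mu,\qquad\|y\|_{L^1}\le C\eta.
$$
We split $W\setminus J$ into at most $2r+2$ intervals $L_k$, $k\ge1$, with end-points $t_k<t_k'$, on which $y$ has a constant value $y_k$. We insert a $y_k$-arc at the beginning of $L_k$ and a $(-y_k)$-arc at its end, and we replace $u|_J$ by $\omega$. Such pairs of arcs were used in~\cite{LM,HL1}. The function $y$ is the primitive of the variation. As in the Goh transformation of~\cite{AB}, the point will be that the critical quadratic terms are controlled by the weak norm $\|y\|_{L^1}$.

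The arcs have total length $O(\kappa^{3/2}h)$. They displace the other parts of the trajectory by $O(h^2)$. So by \eqref{eq:cut} the modified trajectory has length
\begin{equation}
\label{eq:len6}
\ell\le T-h\delta(J)/4+C\kappa^{1/6}h .
\end{equation}

2) Next we compute $\Psi$. By \eqref{eq:CS} and \eqref{eq:BCH} the pair of arcs on $L_k$ acts as $\exp(U_k+\frac12K_k)+O(\mu^3)$, where
$$
U_k=X^{t_k}_{y_k}-X^{t_k'}_{y_k}=-\int_{L_k}X^t_{[u(t),y_k]}\,dt,\qquad K_k=[X^{t_k}_{y_k},U_k]=O(\mu\eta).
$$
The cut acts as $\exp(U_0)+O(h^{N+1})$ with $U_0=X^a_Z$. For all $k\ge0$ we have
\begin{equation}
\label{eq:Uk}
U_k=X^a_{G_k}+O(\kappa^4\eta),\qquad|G_k|\le C\eta,
\end{equation}
where $G_0=Z_3$ and $G_k=-|L_k|[u_{L_k},y_k]$ for $k\ge1$. Moreover $\sum_kG_k=\int_J[u,y]\,dt=O(h\mu)$. Therefore $U=\sum_kU_k$ is $O(\kappa^3h^3)$.

We apply \eqref{eq:BCH} once more. The quantities $\mu^3$, $\mu\eta^2$, $\eta^3$ and $h^{N+1}$ are $O(\kappa h^6)$, so
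$$
\Psi=\exp\big(U+\tfrac12K\big)+O(\kappa h^6),\qquad K=\sum_{k\ge1}K_k+\sum_{k<l}\pm[U_k,U_l].
$$
Here $K=O(\mu\eta+\eta^2)=O(\kappa^2h^5)$. It follows that
\begin{equation}
\label{eq:e6}
\sigma\le C\kappa^3h^3,\qquad e=U(q_0)+\tfrac12K(q_0)+O(\kappa h^6).
\end{equation}

3) We claim that
\begin{equation}
\label{eq:claim6}
\dist(e,\Gamma^{j-1})\le C\kappa h^j,\qquad j=1,\dots,6.
\end{equation}
For $j\le2$ this is clear. Let $j\ge3$. Since $U_k(q_0)\in\Gamma^2$ for $k\ge1$, the argument used for \eqref{eq:e0} gives
$$
\dist(U(q_0),\Gamma^{j-1})=\dist(X^a_Z(q_0),\Gamma^{j-1})\le C\kappa^3h^j+Ch^{j+1}.
$$
Together with the bound for $K$ this proves \eqref{eq:claim6} for $j\le5$. For $j=6$ it remains to show that $\langle\lambda,K(q_0)\rangle=O(\kappa^3\eta^2)=O(\kappa h^6)$ for every unit covector $\lambda$ that annihilates $\Gamma^5$.

By \eqref{eq:Uk} we have $[U_k,U_l]=X^a_{[G_k,G_l]}+O(\kappa^4\eta^2)$. Each $G_k$ is a combination, with coefficients $O(\eta)$, of brackets of three vectors of the kind allowed in Lemma~\ref{lem:gain}. So these terms have the required size.

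To estimate $K_k$ we apply \eqref{eq:deriv} a second time, inside the integral that defines $U_k$. We obtain
$$
K_k=X^{t_k}_{Y'}+X^{t_k}_{[y_k,Y'']}+O(|L_k|^3|y_k|^2),
$$
where $Y'\in\fn_5$, $Y''\in\fn_4$ and $|Y''|\le C|L_k|^2|y_k|$. Recall that $|L_k||y_k|\le C\eta$. At $q_0$ the first term is annihilated by $\lambda$. The second contributes $O(\kappa^3\eta^2)$ by Lemma~\ref{lem:gain}, because $y_k\in\fn_2(V)$. The third is $O(\kappa^4\eta^2)$. This proves \eqref{eq:claim6}.

4) By \eqref{eq:claim6} and \eqref{eq:e6} we have $\|e\|_\Gamma\le C\kappa^{1/6}h$ and $(\sigma|e|)^{1/6}\le C\kappa h$. The result follows from Lemma~\ref{lem:correct} and \eqref{eq:len6}.
\end{proof}

\subsection{Counting the scales}

We call an interval $J$ \textit{$\kappa$-bad} if $\delta(J)>C_0\kappa^{1/6}$.

\begin{lemma}
\label{lem:count}
Let $\kappa$ be small. If $J^1,\dots,J^p$ are $\kappa$-bad, lie in one interval $W$ with $|W|\le\kappa^4$, and satisfy $|J^{l+1}|\le\kappa^5|J^l|$, then $p\le C\log(1/\kappa)$.
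\end{lemma}
\begin{proof}
Let $S_l=\bigcup_{i<l}S_\kappa(J^i)$. By Lemma~\ref{lem:chords} the space $V(S_l)$ is $\kappa$-spanned by subintervals of $W$ of length at least $|J^l|/\kappa^4$. Suppose that $D(S_{l+1})\le2D(S_l)$. Then, by the same lemma, $S_\kappa(J^l)$ lies within $2\kappa$ of $V(S_l)$, and Proposition~\ref{prop:six} says that $J^l$ is not $\kappa$-bad. Hence $D(S_{l+1})>2D(S_l)$ for all $l\le p$. But $1\le D(S_l)\le C\kappa^{-r}$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
We first show that $\eps(h)=\sup_{|J|\le h}\sqrt{\delta(J)}$ tends to zero with $h$. Otherwise, for some small $\kappa$, there is a sequence of $\kappa$-bad intervals that converges to a point. A suitable subsequence contradicts Lemma~\ref{lem:count}.

Now let $I_k$ be a nest and let $\kappa$ be small. At most $C\log(1/\kappa)$ of its intervals are longer than $\kappa^4$. The other indices can be split into at most $C\log(1/\kappa)$ arithmetic progressions, along each of which the ratio of consecutive lengths is at most $\kappa^5$. By Lemma~\ref{lem:count} the nest contains at most $C\log^2(1/\kappa)$ intervals that are $\kappa$-bad. Therefore, for small $|I_0|$,
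$$
\sum_k\sqrt{\delta(I_k)}=\int_0^{\eps(|I_0|)}\#\{k:\sqrt{\delta(I_k)}>\tau\}\,d\tau\le C\int_0^{\eps(|I_0|)}\log^2(1/\tau)\,d\tau .
$$
The right-hand side tends to zero with $|I_0|$. So $u$ is continuous by Corollary~\ref{cor:campanato}.
\end{proof}

\subsection{Rank two and Carnot groups}

\begin{proof}[Proof of Corollary~\ref{cor:seven}]
Let the step be at most $s$, where $s=6$ or $s=7$. If the order is less than $s$, then Theorem~\ref{thm:main} applies. Otherwise some $\lambda\ne0$ annihilates $\Gamma^{s-1}$, and by \eqref{eq:deriv}
\begin{equation}
\label{eq:top}
\langle\lambda,X^t_{[u(t),Y]}(q_0)\rangle=0\qquad\text{for a.e. }t\text{ and all }Y\in\fn_{s-1}.
\end{equation}

In a Carnot group we may assume that $q_0$ is the identity and pass to the subgroup generated by the essential values of $u$. So we may assume from the start that these values span the first layer. For $Y\in\fn_s$ we have $X^t_Y=f_Y$. Then \eqref{eq:top} shows that $\lambda$ annihilates the layer of degree $s$ as well as the lower ones, which is impossible.

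Let $r=2$ and $\lambda(t)=(\Phi_t^{-1})^*\lambda\in T^*M$. For each $t_0$ there is $Y\in\fn_{s-1}$ such that the linear form $y\mapsto\langle\lambda(t_0),f_{[y,Y]}\rangle$ on $\R^2$ is not zero. So near $t_0$ equation \eqref{eq:top} determines $u(t)$, up to sign, as a smooth function of $\lambda(t)$. Hence $\dot\lambda=\varsigma(t)E(\lambda)$, where $E$ is a smooth vector field and $\varsigma=\pm1$. Since $\gamma$ is injective, a primitive of $\varsigma$ is injective and thus monotone. So $\varsigma$ is constant and $\gamma$ is smooth.
\end{proof}

\section{Smoothness on an open dense set}
\label{sec:dense}

In this section we prove Theorem~\ref{thm:dense}. As in~\cite{sussmann} (see also~\cite{BPR}) we lift the curve and reduce the rank. In the analytic case one then restricts the system to an orbit, but for smooth fields the brackets need not span its tangent space. The situation is similar to that of an extremal of infinite order in~\cite[Section 4]{AB}, where differentiation produces no new conditions. We will show that the remaining constraints are satisfied to infinite order, so that they can be restored at a negligible cost.

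It is enough to show that a given interval $J_0$ has a subinterval on which $u$ is smooth. All intervals below are compact and have positive length. A \textit{reduction of rank $d$} on $J\subset J_0$ consists of
\begin{itemize}
\item an open set $\cO$ in a Euclidean space and a smooth map $\pi:\cO\to M$;
\item smooth maps $b_1,\dots,b_d:\cO\to\R^r$ that are orthonormal for $|\cdot|_{\pi(\xi)}$ at every $\xi\in\cO$;
\item smooth vector fields $E_1,\dots,E_d$ on $\cO$ with $d\pi(E_i)=\sum_jb_i^j\,f_j\circ\pi$;
\item a solution $\psi:J\to\cO$ of $\dot\psi=\sum w_iE_i(\psi)$ with $\pi\circ\psi=\gamma$ and $u=\sum w_ib_i(\psi)$.
\end{itemize}
Then $|w|=1$, so $d\ge1$. A chart of $M$ gives a reduction of rank $r$. Let $d$ be the minimal rank over all reductions on all subintervals of $J_0$.

\begin{lemma}
\label{lem:invariant}
In a reduction of minimal rank, if a smooth function $\phi$ vanishes on $\psi(J')$ for an interval $J'\subset J$, then so do all the functions $E_i\phi$.
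\end{lemma}
\begin{proof}
On $J'$ the control $w$ is orthogonal to the vector $(E_1\phi,\dots,E_d\phi)(\psi)$. Suppose that this vector is not zero at some time $t_0\in J'$. Near $\psi(t_0)$ choose a smooth orthonormal frame of its orthogonal complement in $\R^d$. The corresponding combinations of the $E_i$ and of the $b_i$ form a reduction of rank $d-1$ on a smaller interval, which is a contradiction.
\end{proof}

\begin{lemma}
\label{lem:flat}
In a reduction of minimal rank there is an interval $J'=[a,b]\subset J$ with the following property. Let $\psi'$ be the trajectory that starts at $\psi(a)$ with a control $w'$, where $\eps=\|w'-w\|_{L^\infty(J')}$ is small. If a smooth function $\phi$ vanishes on $\psi(J')$, then $\phi\circ\psi'=O(\eps^k)$ on $J'$ for every $k$.
\end{lemma}
\begin{proof}
Choose $J'$ and smooth functions $y_1,\dots,y_p$, defined near $\psi(J')$, that vanish on $\psi(J')$ and have independent differentials there, with $p\ge0$ as large as possible. After shrinking $J'$ we complete them to coordinates $(x,y)$ near $\psi(J')$.

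If $\phi$ vanishes on $\psi(J')$, then so does $\partial_x\phi$. Otherwise we could add $\phi$ to the $y_j$ on a smaller interval. By induction all $x$-derivatives of $\phi$ vanish on $\psi(J')$. Since $|\psi'(t)-\psi(t)|\le C\eps$, the Taylor formula gives
\begin{equation}
\label{eq:taylor}
|\phi(\psi'(t))|\le C_k\big(|y(\psi'(t))|+\eps^k\big).
\end{equation}
By Lemma~\ref{lem:invariant} this applies to the functions $E_iy_j$. Hence the derivative of $y\circ\psi'$ is bounded by the right-hand side of \eqref{eq:taylor}. The Gronwall inequality gives $y\circ\psi'=O(\eps^k)$, and we use \eqref{eq:taylor} again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Fix a reduction of rank $d$. On each subinterval of $J$ consider the solutions of the adjoint equation $\dot\lambda=-\sum w_i\,\lambda\,DE_i(\psi)$ that annihilate all the $E_i(\psi)$. We shrink $J$ so that the dimension $c$ of this space is maximal. A basis $\lambda_1,\dots,\lambda_c$ then remains a basis on every smaller interval.

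The curve $(\psi,\lambda_1,\dots,\lambda_c)$ is a trajectory, with control $w$, of the lifted fields
$$
(E_i,-\lambda_1DE_i,\dots,-\lambda_cDE_i).
$$
This is again a reduction of rank $d$, and the functions $h_{ji}=\langle\lambda_j,E_i\rangle$ vanish along its curve. Let $[a,b]$ be the interval given by Lemma~\ref{lem:flat} for this lifted reduction.

Let $F$ be the end-point map of the fields $E_i$ on $L^\infty([a,b],\R^d)$ with initial point $\psi(a)$. The covectors $\lambda_j(b)$ form a basis of the annihilator of the image of $dF[w]$. Let $\Sigma$ be a complement of this image, and let $v\in\ker dF[w]$. By the implicit function theorem there is a smooth family $w_\eps=w+\eps v+O(\eps^2)$ with $F(w_\eps)-F(w)\in\Sigma$. Let $(\psi^\eps,\lambda_1^\eps,\dots,\lambda_c^\eps)$ be the lifted trajectory with control $w_\eps$ and unchanged initial point. By Lemma~\ref{lem:flat}, for every $k$,
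$$
\Big\langle\lambda_j^\eps(b),\frac d{d\eps}F(w_\eps)\Big\rangle=\int_a^b\sum_i\langle\lambda^\eps_j,E_i(\psi^\eps)\rangle\,\partial_\eps w_{\eps,i}\,dt=O(|\eps|^k).
$$
The vector $\frac d{d\eps}F(w_\eps)$ lies in $\Sigma$, and the restrictions of the $\lambda_j^\eps(b)$ to $\Sigma$ converge to a basis of $\Sigma^*$. Hence $F(w_\eps)-F(w)=O(|\eps|^k)$ for every $k$.

The curve $\pi\circ\psi^\eps$ is a trajectory of \eqref{eq:problem} of length $\int|w_\eps|$. The sub-Riemannian distance is locally bounded by a positive power of the Euclidean one~\cite{ABB}. So its end-point can be joined to $\gamma(b)$ by a curve of length $o(\eps)$. By minimality
$$
b-a\le\int_a^b|w_\eps|\,dt+o(\eps)=b-a+\eps\int_a^b\langle w,v\rangle\,dt+o(\eps)
$$
for both signs of $\eps$. Thus the functional $\int\langle w,\cdot\rangle$ vanishes on $\ker dF[w]$, and so it factors through $dF[w]$. This means that $w_i=\langle p,E_i(\psi)\rangle$ for a solution $p$ of the adjoint equation. Then $(\psi,p)$ solves a smooth autonomous ODE, and $u=\sum w_ib_i(\psi)$ is smooth on $[a,b]$.
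\end{proof}

\section{An example of step seven}
\label{sec:example}

We finally show that the quadratic error of Section~\ref{sec:heur} is a real obstruction.

\begin{proposition}
\label{prop:example}
There is a smooth structure of rank four and step seven on $\R^6$ with a minimizer that is not $C^1$.
\end{proposition}

The last coordinate will integrate a squared constraint, and we will estimate this integral from below near the maximum of the integrand. This device comes from~\cite{LS} and is also used in~\cite{CJM,CLN}.

\subsection{Construction}

Fix smooth functions $\alpha_0,\beta_0:\R\to[0,1]$. The first is supported in $(0.9,1.1)$ and equals one on $[0.95,1.05]$. The second is supported in $(0.7,0.8)$ and equals one near $0.75$. For $k\ge0$ put
$$
s_k=2^{-k},\qquad\beta_k(s)=2^{-k^2}\beta_0(2^ks),\qquad\alpha(s)=\sum_{k\ge0}2^{-k^2}\alpha_0(2^ks).
$$
We will choose small numbers $c_k>0$. Below, $C$ denotes absolute constants and $K_k$ denotes constants that depend only on $k$. Neither depends on the choice of these numbers.

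A \textit{$k$-crossing} is a rectifiable curve in the strip $s_{k+1}\le s\le s_k$ of the $(s,y)$-plane that goes from the left side to the right side. Let $g_k(c)\ge0$ be the infimum of the length minus $(s_k-s_{k+1})$, taken over the $k$-crossings with $\int\beta_ky^2ds=-c$. Then $g_k(0)=0$ and
\begin{equation}
\label{eq:gk}
|g_k(c)-g_k(c')|\le K_k|c-c'|^{1/3}\qquad\text{if }|c-c'|\le1.
\end{equation}
Indeed, at a point with $s=0.75s_k$ we can attach to a crossing a rectangular loop of small width $a$ and height $b$, directed away from the axis $y=0$. It changes the integral by at least $2^{-k^2}ab^2$, with either sign, and the change depends continuously on $b$.

Take $c_k\le\int_\R\beta_k$ so small that $\eps_k=g_k(c_k)\le s_k/10$. For a $k$-crossing of length at most $s_k$ with initial ordinate $\bar y$ we have
$$
\int\beta_ky^2ds\ge2^{-k^2}s_k\Big(\bar y^2\int_\R\beta_0-2|\bar y|s_k-s_k^2\Big).
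$$
If the left-hand side is negative, then $|\bar y|\le Cs_k$. So by the Arzel\`a--Ascoli theorem the infimum $g_k(c_k)$ is attained on a crossing $\zeta_k$.

Let $\zeta$ be the plane curve made of the segment from $(-1,0)$ to $(0,0)$, followed by the translates $\zeta_k+(0,y_k)$ in the order of increasing $s$. The $y_k$ are chosen so that $\zeta$ is continuous, and $|y_k|\le C$. The length of $\zeta$ is $L=2+\sum\eps_k\le3$. We parametrize $\zeta$ on $[0,1]$ with constant speed. The function
$$
B(s,y)=\sum_{k\ge0}\beta_k(s)\Big((y-y_k)^2+\frac{c_k}{\int_\R\beta_k}\Big)
$$
is smooth, and $\int B\,ds$ vanishes over each of the translated crossings.

On $\R^6$ with coordinates $(x,w,s,y,p,z)$ we declare orthonormal the fields
$$
f_1=\partial_x+w^4\partial_p+\big(\alpha(s)^6p^2+w^6\big)\partial_z,\qquad f_2=\partial_w,\qquad f_3=\partial_s+B\,\partial_p,\qquad f_4=\partial_y .
$$
We have $(\mathrm{ad}f_2)^4f_1=24\partial_p+360w^2\partial_z$ and $(\mathrm{ad}f_2)^6f_1=720\partial_z$, so the step is at most seven. Let
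$$
\gamma(t)=\big(t,0,\zeta(t),p(t),0\big),\qquad p(t)=\int_0^tB(\zeta)\,\dot s\,d\tau .
$$
The distance between $\supp\alpha$ and $\supp\beta_k$ is at least $s_k/10$. Since $\eps_k\le s_k/10$, the curve $\zeta_k$ cannot go back by that much. So whenever $\alpha(s)\ne0$, it either has not yet met $\supp\beta_k$ or will not meet it again. Thus $\alpha(s)p=0$ along $\gamma$, and $\gamma$ is a trajectory of constant speed $\sqrt{1+L^2}$.

Before the time $t=1/L$ we have $\dot s=L$. Since $c_k>0$, each crossing has $\dot s<0$ on a set of positive measure, and these sets accumulate at $t=1/L$. So $\gamma$ is not $C^1$.

\subsection{Minimality}

Consider a trajectory on $[0,1]$ with the same end-points and with constant speed at most $\sqrt{1+L^2}<4$. All its coordinates are bounded by $C$. Let $\nu$ be the measure of the set where $\dot x\le1/2$, and let $L'$ be the length of the projection to the $(s,y)$-plane. Since $\int\dot x=1$, the square of the length of the trajectory is at least
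\begin{equation}
\label{eq:energy}
1+\int_0^1(\dot x-1)^2dt+L'^2\ge1+\frac\nu4+L'^2 .
\end{equation}

Put $F=(\alpha^6p^2+w^6)^{1/6}$ along the trajectory. Since $\alpha B=0$, we have
$$
\Big|\frac d{dt}F^6\Big|=\big|6\alpha^5\alpha'\dot s\,p^2+2\alpha^6p\,w^4\dot x+6w^5\dot w\big|\le CF^5 .
$$
So $F$ is $C$-Lipschitz. As $F(0)=0$, this gives $(\max F)^7\le C\int F^6$. On the other hand $z$ vanishes at both ends, and therefore
$$
0=\int_0^1F^6\dot x\,dt\ge\frac12\int_0^1F^6dt-5\nu(\max F)^6 .
$$
Hence $|w|\le\max F\le C\nu$ and $\int F^6\le C\nu^7$.

Suppose that $s(t)=s_k$. Then $t\ge1/4$, and on $[t-s_k/80,t]$ we have $\alpha=2^{-k^2}$ and $B=0$. On this interval $p$ varies by at most $C\nu^4$, and $\int p^2\le K_k\nu^7$. So $|p(t)|\le K_k\nu^{7/2}$.

The projection of the trajectory contains an arc from $s=-1$ to $s=0$ and a $k$-crossing for every $k$, on non-overlapping time intervals. For the $k$-crossing we take the arc that ends at the first visit to $s_k$ and starts at the last preceding visit to $s_{k+1}$. The bounds for $p$ and $w$ give $|\int B\,ds|\le K_k\nu^{7/2}$ on it. In other words
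$$
\int\beta_k(y-y_k)^2ds=-c_k',\qquad|c_k'-c_k|\le K_k\nu^{7/2}.
$$
By \eqref{eq:gk} we get $\eps_k-g_k(c_k')\le K_k\nu^{7/6}$. If $|c_k'-c_k|>1$, the same bound follows from $\eps_k\le1$. Therefore
$$
L-L'\le\sum_k\min\{\eps_k,K_k\nu^{7/6}\}\le\nu\sum_k\eps_k^{1/7}K_k^{6/7}.
$$
By \eqref{eq:gk} we can choose the $c_k$ so small that the last sum is at most $1/24$. Then $L'^2\ge L^2-2L(L-L')\ge L^2-\nu/4$, and \eqref{eq:energy} is at least $1+L^2$. So $\gamma$ minimizes the length. By Theorem~\ref{thm:main} the step along $\gamma$ is exactly seven, and Proposition~\ref{prop:example} is proved.

\end{document}
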